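\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Mod}{\operatorname{Mod}}
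\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Tensor categories from a derived Tannakian viewpoint]{Tensor categories in positive characteristic\\ from a derived Tannakian viewpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Deligne's existence theorem for fiber functors holds in characteristic $p$, provided that fiber functors take values in perfect complexes over a nonconnective $\Einf$-algebra. The derived category of any symmetric tensor category of moderate growth, the Verlinde categories included, is then the category of perfect complexes on its stack of fiber functors. The existence theorem extends to rigid additive categories. It follows that an associative algebra in characteristic $p$ satisfies a polynomial identity if and only if it embeds in the endomorphism ring of such a perfect complex.
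\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $\XX$ be an algebraic stack over a field $k$. The perfect complexes on $\XX$ form a stable symmetric monoidal $\infty$-category $\Perf(\XX)$, and in good cases this category determines $\XX$. For schemes this goes back to Balmer \cite{Bal}. Fukuyama and Iwanari \cite{FI} recognized the statement as a form of Tannaka duality. For a class of schemes and Deligne--Mumford stacks they identified morphisms $S\to\XX$ with symmetric monoidal functors $\Perf(\XX)\to\Perf(S)$. Reconstruction theorems of this kind are now available in great generality \cite{SAG}, \cite{Bh}, \cite{BHL}.

The other half of Tannakian theory starts from an abstract tensor category and asks whether it has a fiber functor at all. Over an algebraically closed field of characteristic zero, Deligne \cite{Del} proved that a pre-Tannakian category has a fiber functor to super vector spaces if and only if it has moderate growth. For stable $\infty$-categories in characteristic zero there are recognition theorems of Iwanari \cite{Iw} and Hyslop \cite{Hys}.

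In characteristic $p$ Deligne's theorem is false. The basic counterexamples are the Verlinde category $\Ver_p$ for $p\ge5$ and the higher Verlinde categories $\Ver_{p^n}$ of \cite{BEO}, \cite{Cou}. The usual response has been to take these categories as the new targets. Ostrik \cite{Os} proved that symmetric fusion categories map to $\Ver_p$. Coulembier, Etingof and Ostrik \cite{CEO} extended this to Frobenius exact categories of moderate growth. Benson, Etingof and Ostrik \cite{BEO} conjecture that every category of moderate growth maps to $\bigcup_n\Ver_{p^n}$, and the case of finite categories was recently proved in \cite{CF} and \cite{OAI}. In another direction, Nuiten, To\"en and Vezzosi \cite{NTV} have a Tannaka duality for $\infty$-categories over any base ring. They equip the category with additional structure and assume that a fiber functor exists.

Our purpose is to show that the derived theory needs neither new targets nor additional structure. By a {\it derived fiber functor} we mean a $k$-linear exact symmetric monoidal functor to $\Perf(R)$, where $R$ is an $\Einf$-algebra over $k$ which need not be connective. For a pre-Tannakian category $\AAA$ over any field of characteristic $p$ we prove (Theorem~\ref{deligne}):
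\begin{quote}
{\it $\AAA$ has moderate growth if and only if $\Db(\AAA)$ has a conservative derived fiber functor.}
\end{quote}
In fact $R$ can be given a grading by a free abelian group so that $\Db(\AAA)$ becomes a {\it full} subcategory of the perfect graded $R$-modules. From this we deduce that $\Db(\AAA)$ is the category of perfect complexes on its stack of derived fiber functors, and that this stack is presented by an affine groupoid (Theorem~\ref{duality}). For $\Ver_p$ one can take an algebra $R$ whose homotopy groups are one-dimensional in every degree, and no connective algebra will do if $p\ge5$ (Remark~\ref{verlinde}).

The abelian structure is not used in the construction. The theorem holds for rigid additive categories with no finiteness assumption, once moderate growth is replaced by Schur-finiteness (Theorem~\ref{additive}). Fiber functors also exist on every rigid stable $\infty$-category generated by such a category (Theorem~\ref{main}). This generality has a consequence in ring theory. An algebra with a polynomial identity need not embed in a matrix algebra over a commutative ring \cite{Sm}. In characteristic $p$ we show that it always embeds in the endomorphism ring of a perfect module over an $\Einf$-algebra, and that this property characterizes such algebras (Theorem~\ref{PI}).

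The main idea is a splitting principle. In characteristic $p$, every Schur-finite object is killed by some antisymmetrizer; for pre-Tannakian categories this is due to \cite{CEO}. The object is therefore a summand of one that satisfies all the relations of the standard representation of $GL_N$. There need be no nonzero algebra of frames of this object. However, Kempf's vanishing theorem guarantees that the algebra corresponding to the flag variety survives in any category, and over this algebra the object becomes an iterated extension of line bundles. The use of flags goes back to Grothendieck, and descent along flag varieties is used in equivariant homotopy theory in \cite{MNN}. What we add is that it applies to an abstract object in characteristic $p$.

The paper proceeds as follows. Section~\ref{sec:2} fixes the language. In Section~\ref{sec:3} we prove the lemmas on symmetric groups which separate characteristic $p$ from characteristic zero. Section~\ref{sec:4} contains the splitting principle. The main theorems and their applications are proved in Section~\ref{sec:5}.

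\section{Preliminaries on rigid categories and graded modules}\label{sec:2}

Unless otherwise stated, $k$ is a field of characteristic $p>0$. Our general reference for $\infty$-categories is \cite{HA}. We write $\mathrm{h}\CCC$ for the homotopy category of $\CCC$ and $\RHom$ for mapping complexes.

\subsection{Rigid categories}
A {\it rigid category} is an essentially small, $k$-linear, additive, symmetric monoidal ordinary category in which the tensor product is bilinear and every object is dualizable. A {\it tensor functor} is a $k$-linear symmetric monoidal functor.

An object $X$ is {\it Schur-finite} if the homomorphism
\[
k\SG_n\longrightarrow\End(X^{\otimes n})
\]
fails to be injective for some $n$. A category is Schur-finite if all its objects are. We put
\[
s_n=\sum_{\sigma\in\SG_n}\sigma,\qquad a_n=\sum_{\sigma\in\SG_n}\operatorname{sgn}(\sigma)\,\sigma .
\]
We say that $f\in k\SG_n$ {\it vanishes on} $X$ if it acts by zero on $X^{\otimes n}$. If $a_n$ vanishes on $X$, then so does $a_{n'}$ for every $n'\ge n$.

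A {\it pre-Tannakian category} is an abelian rigid category with $\End(\one)=k$ in which every object $X$ has finite length $\ell(X)$. In such a category the tensor product is exact, $\one$ is simple, and a tensor product of nonzero objects is nonzero (cf.\ \cite[Section 1]{DM}). It has {\it moderate growth} if for every $X$ there is a constant $c$ such that $\ell(X^{\otimes n})\le c^n$ for all $n$.

\subsection{$\infty$-categories of complexes}
A {\it rigid stable category} is a small, idempotent complete, stable, $k$-linear symmetric monoidal $\infty$-category $\CCC$ in which every object is dualizable. Tensor functors between such categories are required to be exact. In $\Ind\CCC$, the compact objects and the dualizable objects both coincide with the objects of $\CCC$. The basic example is $\Perf(R)\subset\Mod(R)$ for an $\Einf$-algebra $R$ over $k$. We never assume that $R$ is connective.

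For a rigid category $\AAA$, let $\KKK(\AAA)$ be the idempotent completion of the $\infty$-category of bounded complexes in $\AAA$. Thus $\Ind\KKK(\AAA)$ is the $\infty$-category of additive presheaves of spectra on $\AAA$, with the Day convolution. For $X,Y\in\AAA$, the complex $\RHom(X,Y)$ is $\Hom_\AAA(X,Y)$ placed in degree zero. Every tensor functor from $\AAA$ to a rigid stable category extends uniquely to $\KKK(\AAA)$; see \cite[4.8.1]{HA} and \cite[C.1.5]{SAG}. If $\AAA$ is abelian, then $\Db(\AAA)$ is the quotient of $\KKK(\AAA)$ by the tensor ideal of acyclic complexes.

We call a rigid stable category $\CCC$ {\it moderate} if there are a Schur-finite rigid category $\AAA$ and a tensor functor $\AAA\to\CCC$ whose image generates $\CCC$ as a thick subcategory. Here the functor is a functor of $\infty$-categories.

\begin{Remark}
The following rigid stable categories are moderate.
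\begin{enumerate}
\item $\KKK(\AAA)$ for a Schur-finite $\AAA$, and $\Db(\AAA)$ if $\AAA$ is also abelian.
\item A category with a bounded $t$-structure whose heart contains $\one$, is closed under tensor products and duals, and is Schur-finite. It need not be the derived category of its heart.
\item The idempotent completed quotient of a moderate category by a thick tensor ideal. Stable module categories of finite group schemes are examples.
\item $\Perf(\XX)$ for a quasi-compact stack on which vector bundles generate the perfect complexes. This includes the stacks in the main theorem of \cite{FI}.
\end{enumerate}
\end{Remark}

\subsection{Graded modules}
Let $\Gamma$ be an abelian group. We write $(\Ind\CCC)^\Gamma$ for the $\infty$-category of $\Gamma$-graded objects with the Day convolution. The grading introduces no signs. Objects of $\CCC$ are placed in degree zero, and $M(\gamma)_\delta=M_{\gamma+\delta}$.

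For a $\Gamma$-graded $\Einf$-algebra $R$ over $k$, let $\Mod^\Gamma(R)$ be the $\infty$-category of graded modules. Let $\Perf^\Gamma(R)$ be the thick subcategory generated by the modules $R(\gamma)$. Forgetting the grading, $M\mapsto\overline M=\bigoplus_\gamma M_\gamma$, is symmetric monoidal. For $M,M'\in\Perf^\Gamma(R)$ we have
\[
\RHom(\overline M,\overline{M'})\simeq\bigoplus_\gamma\RHom(M,M'(\gamma)),
\]
as one checks on generators. Hence $\Perf^\Gamma(R)\to\Perf(\overline R)$ is faithful on homotopy categories. In particular it is conservative.

Let $A$ be a commutative algebra in $(\Ind\CCC)^\Gamma$, and let $\Mod_A$ be its $\infty$-category of modules. We say that $X\in\CCC$ is {\it $A$-cellular} if $X\otimes A$ lies in the thick subcategory of $\Mod_A$ generated by the modules $A(\gamma)$. The $A$-cellular objects form a thick subcategory which contains $\one$ and is closed under tensor products and duals. They are also $A'$-cellular for every commutative $A$-algebra $A'$.

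\begin{Lemma}\label{morita}
Suppose that every object of $\CCC$ is $A$-cellular. Let $R$ be the graded $\Einf$-algebra with $R_\gamma=\RHom(\one,A_\gamma)$. Then there is a symmetric monoidal equivalence $\Mod^\Gamma(R)\simeq\Mod_A$. If the unit $\one\to A_0$ is an equivalence, then the resulting tensor functor
\[
\CCC\longrightarrow\Perf^\Gamma(R),\qquad X\longmapsto X\otimes A,
\]
is fully faithful.
\end{Lemma}

\begin{proof}
Base change along $R\otimes_k\one\to A$ gives a colimit-preserving tensor functor $\Mod^\Gamma(R)\to\Mod_A$. It takes the compact generators $R(\gamma)$ to the compact objects $A(\gamma)$. By the definition of $R$, it induces equivalences on the mapping complexes between them. Hence it is fully faithful. By assumption its image contains the objects $X\otimes A(\gamma)$ with $X\in\CCC$. These generate $\Mod_A$, so the functor is an equivalence. The last assertion follows from
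\[
\RHom_{\Mod_A}(X\otimes A,Y\otimes A)\simeq\RHom(X,Y\otimes A_0).\qedhere
\]
\end{proof}

\section{Vanishing lemmas}\label{sec:3}

For pre-Tannakian categories, the relation between Schur-finiteness, moderate growth and the vanishing of antisymmetrizers is established in \cite[Section 4]{CEO}. We need it for additive categories, so we give direct proofs. We write $S^\mu$ for the Specht module of a partition $\mu$; see \cite{Jam}.

\begin{Lemma}\label{square}
Let $r\ge1$ be such that $r+1$ is a power of $p$, and put $m=r^2$. Let $M$ be a $k\SG_m$-module on which $s_m$ or $a_m$ acts nontrivially. Then $k\SG_r\subset k\SG_m$ acts faithfully on $M$, and $\dim_kM\ge(r/6)^m$.
\end{Lemma}

\begin{proof}
Both conclusions are unchanged by tensoring with the sign representation. We may therefore assume that $s_mx\ne0$ for some $x\in M$.

Let $P=k\SG_m\,e$ be the projective cover of the trivial module, where $e$ is a primitive idempotent. The socle of $P$ is simple, and it is spanned by $s_m=s_me$. The map $P\to M$, $y\mapsto yx$, is nonzero on the socle, so it is injective.

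Let $\mu=(r,\ldots,r)$ be the square partition of $m$. We claim that $S^\mu$ is a subquotient of $P$. By the kernel intersection theorem \cite[17.18]{Jam}, $S^\mu$ is the common kernel, on the module of $\mu$-tabloids, of the maps which move $j$ entries from one row to the preceding row in all possible ways, for $1\le j\le r$. Such a map takes the sum of all tabloids to $\binom{r+j}{j}$ times the sum of all tabloids of the new shape. This coefficient is divisible by $p$, because $r+1$ is a power of $p$. Hence $S^\mu$ contains the trivial module (cf.\ \cite[24.4]{Jam}).

The algebra $k\SG_m$ has a filtration by two-sided ideals with subquotients $C^\lambda\otimes_k(C^\lambda)^{\mathrm{op}}$, where $C^\lambda$ runs through the duals of the Specht modules \cite{Mur}. Multiply this filtration on the right by $e$. Since $C^\mu$ has a trivial composition factor, $(C^\mu)^{\mathrm{op}}e\neq0$. Thus $C^\mu$ is a subquotient of $P$. As $P$ is self-dual, the claim follows.

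It remains to prove both conclusions for $S^\mu$. Fill the square with $1,\ldots,m$, one antidiagonal after another, to obtain a standard tableau $t$. For every permutation $\sigma$ of the $r$ entries on the longest antidiagonal, the tableau $\sigma t$ is again standard. Standard polytabloids are linearly independent. Hence $S^\mu$ contains the regular representation of a subgroup conjugate to $\SG_r$. Finally, every hook of $\mu$ has length less than $2r$, so
\[
\dim S^\mu\ge\frac{m!}{(2r)^m}\ge\Bigl(\frac{m}{6r}\Bigr)^m=\Bigl(\frac r6\Bigr)^m.\qedhere
\]
\end{proof}

\begin{Lemma}\label{alternating}
Let $X$ be a Schur-finite object of a rigid category, and put $Y=X^{\oplus p}$. Then there is an integer $N\ge1$ such that $\dim Y=N$ in $\End(\one)$ and $a_{N+1}$ vanishes on $Y$.
\end{Lemma}

\begin{proof}
Let $0\ne f\in k\SG_n$ vanish on $X$. Choose $r\ge n$ as in Lemma~\ref{square}, and let $\SG_m$ act on $M=\End(X^{\otimes m})$ by composition on the left. Then $f$ annihilates $M$, so $k\SG_r$ does not act faithfully. By Lemma~\ref{square}, $a_m$ vanishes on $X$.

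Put $N=pm$. Both $\dim Y$ and $N$ are zero in $\End(\one)$. The object $Y^{\otimes N}$ is a sum of copies of $X^{\otimes N}$ indexed by the maps $\phi:\{1,\ldots,N\}\to\{1,\ldots,p\}$. Each $\phi$ is constant on some set $I$ of $m$ elements. The antisymmetrizer $a_I$ of $I$ annihilates the summand indexed by $\phi$, and $a_N\in k\SG_N\,a_I$. Thus $a_N$ vanishes on $Y$, and so does $a_{N+1}$.
\end{proof}

The next lemma gives the necessity of Schur-finiteness. Its proof is a modular version of the filtration argument of \cite{Maz} and \cite{Hys}.

\begin{Lemma}\label{perfect}
Let $M$ be a perfect module over an $\Einf$-algebra $R$ over $k$. Then for some $n$ there is a nonzero idempotent $e\in k\SG_n$ which vanishes on $M$ in $\mathrm{h}\Perf(R)$.
\end{Lemma}

\begin{proof}
The assertion passes to retracts. We may therefore assume that $M$ underlies a finitely filtered module $F$ with $\operatorname{gr}F\simeq R\otimes_kW$, where $W$ is a graded vector space of finite total dimension $d$.

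For $j\ge1$ consider the partition
\[
\lambda=\bigl(j(p-1),\,(j-1)(p-1),\,\ldots,\,p-1\bigr)
\]
of $n=(p-1)j(j+1)/2$. Its hook lengths have the form $pb+c$ with $0\le b<j$ and $1\le c<p$. Hence $S^\lambda$ lies in a block of defect zero, and $\dim S^\lambda\ge(n/3pj)^n$. Choose $j$ so large that $\dim S^\lambda>d^n$. The block is a matrix algebra of size $\dim S^\lambda$, so its central idempotent $e$ annihilates the $d^n$-dimensional module $W^{\otimes n}$.

The homotopy category of filtered $R$-modules is $k$-linear and symmetric monoidal. Idempotents split in it, since it is triangulated and has countable sums. Thus $e$ cuts out a summand of $F^{\otimes n}$. The functor $\operatorname{gr}$ is symmetric monoidal, so the associated graded of this summand is $R\otimes_keW^{\otimes n}=0$. Its filtration is finite, so the summand is zero. Therefore $e$ acts by zero on $M^{\otimes n}$.
\end{proof}

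\section{Symmetric monoidal functors and the splitting principle}\label{sec:4}

Let $G$ be the group scheme $GL_N$ over $k$, with standard representation $V$ and Borel subgroup $B$. Let $\TT_N\subset\rep(G)$ be the full subcategory of finite direct sums of tensor products of copies of $V$ and $V^*$. We use three facts, all valid in every characteristic.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The map $k\SG_n\to\End_G(V^{\otimes n})$ is surjective. Its kernel is zero for $n\le N$, and is the two-sided ideal generated by $a_{N+1}$ for $n>N$ \cite[Theorems 4.1 and 4.2]{DP}.
\item $H^i(G,T)=0$ for $T\in\TT_N$ and $i>0$. Indeed, a tensor product of modules with good filtrations has a good filtration, and such modules are acyclic \cite[II.4.21, II.4.13]{Jan}.
\item For every $G$-module $M$, restriction $H^*(G,M)\to H^*(B,M)$ is an isomorphism. This is a consequence of Kempf's vanishing theorem \cite[II.4.7]{Jan}.
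\end{enumerate}

\begin{Lemma}\label{universal}
Let $Y$ be an object of a rigid category $\AAA$ such that $\dim Y=N$ and $a_{N+1}$ vanishes on $Y$. Then there is a tensor functor $\TT_N\to\AAA$ which takes $V$ to $Y$.
\end{Lemma}

\begin{proof}
Let $\OO(N)$ be the additive envelope of the oriented Brauer category with parameter $N$. It is the free rigid category on an object $U$ of dimension $N$ \cite[Section 10]{Del2}. So there are tensor functors $\OO(N)\to\TT_N$ and $\OO(N)\to\AAA$ taking $U$ to $V$ and to $Y$.

Give $U$ degree $1$ and $U^*$ degree $-1$. There are no nonzero morphisms between words of different degrees, either in $\OO(N)$ or in $\TT_N$. For two words of the same degree, duality and symmetry identify the space of morphisms with $\End(U^{\otimes n})=k\SG_n$ for some $n$. These identifications commute with tensor functors. By (i), the functor $\OO(N)\to\TT_N$ is therefore full, and its kernel is the tensor ideal generated by $a_{N+1}$. It is also essentially surjective. Since $\OO(N)\to\AAA$ annihilates this ideal, it factors through $\TT_N$.
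\end{proof}

\begin{Corollary}\label{bounds}
Let $X$ be a Schur-finite object of a rigid category $\AAA$. Then there are an integer $N$ and a tensor functor $\Phi:\TT_N\to\AAA$ such that $X$ is a summand of $\Phi(V)$. Consequently, for every $n$, the image of $k\SG_n$ in $\End(X^{\otimes n})$ has dimension at most $N^{2n}$, and $a_{N^n+1}$ vanishes on $X^{\otimes n}$.
\end{Corollary}

\begin{proof}
The first assertion follows from Lemmas~\ref{alternating} and~\ref{universal}. The others hold for $V$, and pass to $\Phi(V)$ and its summands.
\end{proof}

We now construct the algebra of the flag variety inside the universal category. Identify the character group of $B$ with $\ZZ^N$. Let $k_\lambda$ be the one-dimensional representation with character $\lambda$, and let $\varepsilon_1,\ldots,\varepsilon_N$ be the weights of $V$.

\begin{Proposition}\label{flag}
There is a commutative algebra $A^{(N)}$ in $(\Ind\KKK(\TT_N))^{\ZZ^N}$ with the following properties.
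\begin{enumerate}
\item The unit $\one\to A^{(N)}_0$ is an equivalence.
\item The module $V\otimes A^{(N)}$ has a finite filtration whose successive cofibers are the $N$ modules $A^{(N)}(\varepsilon_i)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The rule $T(\lambda)\mapsto T|_B\otimes k_\lambda$ defines a tensor functor from the rigid category of finitely supported $\ZZ^N$-graded objects of $\TT_N$ to $\rep(B)$. It extends to a colimit-preserving tensor functor
\[
f^*:(\Ind\KKK(\TT_N))^{\ZZ^N}\longrightarrow\Ind\Db(\rep(B)).
\]
The right adjoint $f_*$ is lax symmetric monoidal. Hence $A^{(N)}=f_*\one$ is a commutative algebra, and $f_*$ lifts to an exact functor with values in $A^{(N)}$-modules.

Let $T\in\TT_N$. By adjunction, the map $\RHom(T,\one)\to\RHom(T,A^{(N)}_0)$ is the composite
\[
\Hom_G(T,k)\longrightarrow\RHom_G(T,k)\longrightarrow\RHom_B(T,k).
\]
The first arrow is an equivalence by (ii), and the second by (iii). The objects $T$ generate $\Ind\KKK(\TT_N)$, so (1) follows.

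For a dualizable object $P$, the projection map $P\otimes A^{(N)}\to f_*f^*P$ is an equivalence of $A^{(N)}$-modules. In particular
\[
f_*(V|_B)\simeq V\otimes A^{(N)},\qquad f_*k_\lambda\simeq A^{(N)}(\lambda).
\]
We obtain (2) by applying $f_*$ to the $B$-stable complete flag in $V$.
\end{proof}

Both properties in Proposition~\ref{flag} are preserved by every colimit-preserving tensor functor. This gives the splitting principle.

\begin{Proposition}\label{splitting}
Let $\CCC$ be a rigid stable category. Let $\Phi_i:\TT_{N_i}\to\CCC$, $i\in I$, be a set of tensor functors. Suppose that $\CCC$ is the smallest thick subcategory which contains $\one$ and the objects $Y_i=\Phi_i(V)$ and is closed under tensor products and duals. Put $\Gamma=\bigoplus_i\ZZ^{N_i}$.

Then there is a commutative algebra $A$ in $(\Ind\CCC)^\Gamma$ such that $\one\to A_0$ is an equivalence and every object of $\CCC$ is $A$-cellular. Moreover $Y_i\otimes A$ is an iterated extension of $N_i$ modules of the form $A(\gamma)$.
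\end{Proposition}

\begin{proof}
Extend $\Phi_i$ to a colimit-preserving tensor functor $\Ind\KKK(\TT_{N_i})\to\Ind\CCC$. Apply it to $A^{(N_i)}$, and extend the result by zero along $\ZZ^{N_i}\subset\Gamma$. We obtain a commutative algebra $A^i$ in $(\Ind\CCC)^\Gamma$ with $A^i_0\simeq\one$, and $Y_i\otimes A^i$ is an iterated extension of $N_i$ twists of $A^i$.

Let $A$ be the coproduct of the commutative algebras $A^i$. It is the filtered colimit of the algebras $\bigotimes_{i\in J}A^i$ for finite $J\subset I$. Since $\Gamma$ is the direct sum of the groups $\ZZ^{N_i}$, we have
\[
\Bigl(\bigotimes_{i\in J}A^i\Bigr)_0\simeq\bigotimes_{i\in J}A^i_0\simeq\one .
\]
Thus $\one\to A_0$ is an equivalence. Base change along $A^i\to A$ gives the required filtration of $Y_i\otimes A$. So every $Y_i$ is $A$-cellular, and hence so is every object of $\CCC$.
\end{proof}

\section{Derived Tannaka duality in positive characteristic}\label{sec:5}

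We begin with the existence of fiber functors, and then turn to duality and to applications.

\begin{Theorem}\label{main}
Let $\CCC$ be a moderate rigid stable category over a field $k$ of characteristic $p$. Then there are a free abelian group $\Gamma$, a $\Gamma$-graded $\Einf$-algebra $R$ over $k$, and a fully faithful tensor functor
\[
\CCC\longrightarrow\Perf^\Gamma(R).
\]
In particular, $\CCC$ has a derived fiber functor $\CCC\to\Perf(\overline R)$ which is faithful on homotopy categories.
\end{Theorem}

\begin{proof}
Choose a tensor functor $\AAA\to\CCC$ with $\AAA$ Schur-finite, whose image generates $\CCC$. Apply Corollary~\ref{bounds} to one object from each isomorphism class in $\AAA$, and compose with $\AAA\to\CCC$. The resulting functors satisfy the hypothesis of Proposition~\ref{splitting}. Now apply Lemma~\ref{morita} to the algebra $A$ given by that proposition.
\end{proof}

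If $\AAA$ is generated by finitely many objects, the proof allows $\Gamma$ to have finite rank. The next two theorems show that Schur-finiteness is the exact condition.

\begin{Theorem}\label{additive}
For a rigid category $\AAA$ over $k$ the following are equivalent.
\begin{enumerate}
\item $\AAA$ is Schur-finite.
\item There is a fully faithful tensor functor $\KKK(\AAA)\to\Perf^\Gamma(R)$ for some graded $\Einf$-algebra $R$ over $k$.
\item There is a faithful tensor functor $\AAA\to\mathrm{h}\Perf(R)$ for some $\Einf$-algebra $R$ over $k$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Theorem~\ref{main} shows that (1) implies (2). Forgetting the grading shows that (2) implies (3). Lemma~\ref{perfect} shows that (3) implies (1).
\end{proof}

\begin{Theorem}\label{deligne}
For a pre-Tannakian category $\AAA$ over $k$ the following are equivalent.
\begin{enumerate}
\item $\AAA$ has moderate growth.
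\item There is a fully faithful tensor functor $\Db(\AAA)\to\Perf^\Gamma(R)$ for some graded $\Einf$-algebra $R$ over $k$.
\item $\Db(\AAA)$ has a conservative derived fiber functor.
\end{enumerate}
\end{Theorem}

\begin{proof}
Assume (1). For every object $X$, the number
\[
\dim\End(X^{\otimes n})=\dim\Hom(\one,(X\otimes X^*)^{\otimes n})\le\ell((X\otimes X^*)^{\otimes n})
\]
is less than $n!$ for large $n$. So $\AAA$ is Schur-finite, and Theorem~\ref{main} gives (2). Forgetting the grading gives (3).

Assume (3), and let $\omega$ be such a functor. For $X\in\AAA$, Lemma~\ref{perfect} gives a nonzero idempotent $e\in k\SG_n$ with $\omega(eX^{\otimes n})=0$. Hence $eX^{\otimes n}=0$, and $X$ is Schur-finite.

We conclude as in \cite{CEO}. Let $Z\in\AAA$ have composition factors $L_1,\ldots,L_l$. A composition series of $Z$ induces a filtration of $Z^{\otimes l}$ with associated graded $(L_1\oplus\cdots\oplus L_l)^{\otimes l}$. One matrix entry of $a_l$ on this object is the identity of $L_1\otimes\cdots\otimes L_l\ne0$. So $a_l$ does not vanish on $Z$. Taking $Z=X^{\otimes n}$, we get $\ell(X^{\otimes n})\le N^n$ from Corollary~\ref{bounds}.
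\end{proof}

\begin{Remark}\label{verlinde}
Let $p\ge5$. The category $\Ver_p$ is the semisimplification of the category of tilting modules for $SL_2$. Its simple objects $L_0=\one,L_1,\ldots,L_{p-2}$ satisfy
\[
L_1\otimes L_i\simeq L_{i-1}\oplus L_{i+1},\qquad L_{-1}=L_{p-1}=0.
\]
The proof of Proposition~\ref{flag} works equally well for tilting modules of $SL_2$, whose bounded homotopy category is $\Db(\rep(SL_2))$. It gives a $\ZZ$-graded algebra $A$, where $A_n\in\Db(\Ver_p)$ is the image of $\mathbb R\Gamma(\mathbb P^1,\OO(n))$.

We have $A_{-1}=0$, $A_0=\one$, and triangles $A_{n-1}\to L_1\otimes A_n\to A_{n+1}$. Unless $p$ divides $n+1$, the Casimir operator separates the two ends already for $SL_2$, so the triangle splits. Induction in both directions gives
\[
A_i\simeq L_i,\quad A_{p+i}\simeq L_{p-2-i}[1]\quad(0\le i\le p-1),\qquad A_{n+2p}\simeq A_n[2].
\]
Thus $\Ver_p$ has a faithful derived fiber functor over an algebra $\overline R$ with $\dim_k\pi_i\overline R=1$ for all $i\in\ZZ$. These are also the dimensions of the Tate cohomology groups of $\ZZ/p$, a group whose representation category has semisimplification $\Ver_p$ (cf.\ \cite{Os}).

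There is no derived fiber functor on $\Ver_p$ over a nonzero connective algebra. Such an algebra maps to a field, and the Euler characteristic would then be a ring homomorphism $K_0(\Ver_p)\to\ZZ$. By the fusion rules, its value on $L_1$ would be $2\cos(j\pi/p)$ for some $0<j<p$, which is not an integer.
\end{Remark}

For a rigid stable category $\CCC$, define its {\it stack of derived fiber functors} by
\[
\FFF_\CCC(S)=\Map^\otimes_k(\CCC,\Perf(S)),
\]
where $S$ runs through all $\Einf$-algebras over $k$ in a fixed universe. If $\CCC=\Perf(\XX)$ for a stack $\XX$ as in \cite{FI}, the main theorem of that paper identifies the restriction of $\FFF_\CCC$ to ordinary rings with $\XX$.

Write $\Spec S$ for the functor corepresented by $S$. For any functor $\FFF$ from $\Einf$-algebras to spaces, put
\[
\QCoh(\FFF)=\lim_{\Spec S\to\FFF}\Mod(S),\qquad\Perf(\FFF)=\lim_{\Spec S\to\FFF}\Perf(S).
\]
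The second category consists of the dualizable objects of the first. We call a map of algebras $S\to S'$ {\it split} if it has an $S$-linear retraction.

\begin{Theorem}\label{duality}
Let $\CCC$ be a moderate rigid stable category over $k$.
\begin{enumerate}
\item There is a morphism $\Spec R^0\to\FFF_\CCC$ whose base change to every affine $\Spec S$ is of the form $\Spec S'\to\Spec S$ with $S\to S'$ split. In particular its \v Cech nerve is an affine groupoid $\Spec R^\bullet$.
\item The natural functors
\[
\Ind\CCC\longrightarrow\QCoh(\FFF_\CCC)\longrightarrow\Tot\Mod(R^\bullet)
\]
are equivalences. Hence $\CCC\simeq\Perf(\FFF_\CCC)$.
\item For every rigid stable category $\CCC'$ there is a natural equivalence
\[
\Map(\FFF_\CCC,\FFF_{\CCC'})\simeq\Map_k^\otimes(\CCC',\CCC).
\]
\end{enumerate}
\end{Theorem}

\begin{proof}
Take the algebra from the proof of Theorem~\ref{main}, forget its grading, and call the result $A$. Every object of $\CCC$ is $A$-cellular, and projection to degree zero is a retraction of $\one\to A$. Put $R^n=\RHom(\one,A^{\otimes(n+1)})$. Lemma~\ref{morita} with $\Gamma=0$ gives equivalences
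\[
\Mod(R^n)\simeq\Mod_{A^{\otimes(n+1)}}
\]
which are compatible with the cosimplicial structure.

An $S$-point of $\FFF_\CCC$ is the same as a colimit-preserving tensor functor $x:\Ind\CCC\to\Mod(S)$. Likewise, an $S$-point of $\Spec R^n$ is such a functor from $\Mod(R^n)$ to $\Mod(S)$ \cite[4.8.5]{HA}. Fiber products of these functors of points are therefore computed by pushouts of presentable symmetric monoidal $\infty$-categories. The pushout of $\Ind\CCC\to\Mod_A$ along $x$ is $\Mod(x(A))$, and $S\to x(A)$ is split. The $(n+1)$-fold pushout of $\Mod_A$ over $\Ind\CCC$ is $\Mod(R^n)$. This proves (1).

For (2) we use the following case of \cite[Proposition 3.22]{Mat}. If the unit of a commutative algebra $A$ in a presentable stable symmetric monoidal $\infty$-category $\mathcal M$ has a retraction, then $\mathcal M\simeq\Tot\Mod_{A^{\otimes(\bullet+1)}}$. Taking $\mathcal M=\Ind\CCC$ shows that the composite in (2) is an equivalence. Taking $\mathcal M=\Mod(S)$ and the algebra $x(A)$ gives
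\[
\Mod(S)\simeq\Tot\QCoh(\Spec S\times_{\FFF_\CCC}\Spec R^\bullet)
\]
for every point $x$. Now pass to the limit over all points. Colimits of space-valued functors commute with base change, and $\QCoh$ takes colimits to limits. We obtain $\QCoh(\FFF_\CCC)\simeq\Tot\Mod(R^\bullet)$. So both functors in (2) are equivalences, and the last assertion of (2) follows by taking dualizable objects.

Finally, (3) follows from
\[
\Map(\FFF_\CCC,\FFF_{\CCC'})\simeq\lim_{\Spec S\to\FFF_\CCC}\Map^\otimes_k(\CCC',\Perf(S))\simeq\Map^\otimes_k(\CCC',\Perf(\FFF_\CCC)).\qedhere
\]
\end{proof}

When there are finitely many simple objects, the stack also determines the abelian category. The proof uses the tensor power argument of \cite[Section 4]{FI}.

\begin{Corollary}
Let $\AAA$ and $\AAA'$ be pre-Tannakian categories over $k$. Suppose that $\AAA$ has moderate growth and that $\AAA'$ has finitely many simple objects. Then $\Map(\FFF_{\Db(\AAA)},\FFF_{\Db(\AAA')})$ is equivalent to the groupoid of exact tensor functors $\AAA'\to\AAA$.
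\end{Corollary}

\begin{proof}
A tensor functor $\Phi:\Db(\AAA')\to\Db(\AAA)$ is the same as a tensor functor $\AAA'\to\Db(\AAA)$ which takes short exact sequences to cofiber sequences. By Theorem~\ref{duality}, it is enough to show that $\Phi(\AAA')\subset\AAA$.

Every object of $\AAA'$ is an iterated extension of simple objects. So the cohomology of all the complexes $\Phi(X)$ with $X\in\AAA'$ lies in one bounded range of degrees. If $H^d(\Phi(X))\ne0$, then $H^{nd}(\Phi(X^{\otimes n}))\ne0$ for all $n$, by the K\"unneth formula. Hence $d=0$.
\end{proof}

We next apply the splitting principle to associative algebras. In characteristic zero, Procesi \cite{Pro} characterized the algebras with trace which embed in $N\times N$ matrices by the Cayley--Hamilton identity. The following theorem requires no trace. Its proof uses two ideas of Kemer \cite{Kem}, \cite{Kem2}: the symmetric identity, which we reprove from Lemma~\ref{square}, and the use of the zero trace.

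\begin{Theorem}\label{PI}
For a unital associative algebra $E$ over $k$ the following are equivalent.
\begin{enumerate}
\item $E$ satisfies a nonzero polynomial identity.
\item There are a $\ZZ^N$-graded $\Einf$-algebra $R$ over $k$ and an object $M$ of $\Perf^{\ZZ^N}(R)$ such that the algebra $\RHom(M,M)$ is $E$ placed in degree zero.
\item $E$ embeds in $\pi_0\RHom(M,M)$ for a perfect module $M$ over some $\Einf$-algebra over $k$.
\end{enumerate}
In $(2)$ one can take $M$ to be an iterated extension of $N$ modules of the form $R(\gamma)$.
\end{Theorem}

\begin{proof}
Assume (1). Let $W_m$ be the space of multilinear polynomials in $x_1,\ldots,x_m$ modulo the identities of $E$. The group $\SG_m$ acts on it by permuting the variables. By Regev's theorem \cite{Reg}, there is a constant $c$ with $\dim W_m\le c^m$ for all $m$. Choose $r>6c$ and $m=r^2$ as in Lemma~\ref{square}. Then $s_m$ annihilates $W_m$. Thus $E$ satisfies
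\begin{equation}\label{sym}
\sum_{\sigma\in\SG_N}x_{\sigma(1)}\cdots x_{\sigma(N)}=0
\end{equation}
for $N=m$, and therefore for all $N\ge m$. Fix such an $N$ which is divisible by $p$.

Let $\OO_E$ be the additive envelope of the following labelled oriented Brauer category. Its objects are words in $U$ and $U^*$. Morphisms are linear combinations of oriented matchings in which every strand carries an element of $E$, and they are multilinear in these labels. To compose two diagrams we stack them and multiply the labels along each strand. The result is declared to be zero if a closed loop appears. Then $\OO_E$ is a rigid category with $\End(U)=E$ and $\dim U=0=N$.

Let $\mathcal I$ be the tensor ideal generated by $a_{N+1}\in\End(U^{\otimes(N+1)})$. We claim that $\mathcal I(U,U)=0$. This space is spanned by diagrams with one input and one output, which contain one box $a_{N+1}$ and otherwise consist of labelled strands.

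If the input is joined directly to the output, then every permutation in the box produces a closed loop, and the diagram is zero. Otherwise the input enters the box and the output leaves it. The remaining $N$ outputs of the box return to its remaining inputs, with labels $b_1,\ldots,b_N$. The box absorbs permutations up to sign, so we may assume that each of these strands returns to the position from which it left. A permutation in the box then produces no closed loop exactly when it is an $(N+1)$-cycle, and all such cycles have the same sign. Hence the diagram is a scalar multiple of
\[
b\,\Bigl(\sum_{\sigma\in\SG_N}b_{\sigma(1)}\cdots b_{\sigma(N)}\Bigr)\,b'
\]
for some $b,b'\in E$. This is zero by (\ref{sym}), which proves the claim.

In $\AAA=\OO_E/\mathcal I$ we thus have $\End(U)=E$, and $U$ satisfies the hypotheses of Lemma~\ref{universal}. Apply Proposition~\ref{splitting} and Lemma~\ref{morita} to $\KKK(\AAA)$ and the single functor $\TT_N\to\AAA$. The image $M$ of $U$ satisfies (2) and the final assertion. Forgetting the grading gives (3).

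Assume (3). By Lemma~\ref{perfect} and Corollary~\ref{bounds}, there is an $N$ such that the image of $k\SG_{n+1}$ in $\End(M^{\otimes(n+1)})$ has dimension at most $N^{2n+2}$ for all $n$. For large $n$ this is less than $n!$, the number of $(n+1)$-cycles. So a nonzero linear combination of $(n+1)$-cycles vanishes on $M$. Compose it with $\id\otimes b_1\otimes\cdots\otimes b_n$, where $b_i\in\End(M)$, and take the partial trace over the last $n$ factors. The $n!$ cycles give the products of $b_1,\ldots,b_n$ in the $n!$ possible orders. We obtain a nonzero multilinear identity of $\End(M)$, and hence of $E$.
\end{proof}

Our last result combines Theorem~\ref{main} with the case of characteristic zero. Hyslop \cite{Hys} proved that a $\QQ$-linear rigid stable category generated by Schur-finite objects has a jointly conservative family of tensor functors to categories $\Perf(L)$, where $L$ is an even $2$-periodic field. This is the only place where we use that theorem. In the next statement the base ring is $\ZZ$.

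\begin{Corollary}
Let $\AAA$ be a $\ZZ$-linear rigid category such that $\AAA\otimes\QQ$ and all the categories $\AAA\otimes\FF_p$ are Schur-finite. Let $\CCC$ be a rigid stable category generated as a thick subcategory by the image of a tensor functor $\AAA\to\CCC$. Then for every nonzero $C\in\CCC$ there are an $\Einf$-ring $R$ and a tensor functor $\omega:\CCC\to\Perf(R)$ with $\omega(C)\ne0$.
\end{Corollary}

\begin{proof}
If $C\otimes\QQ\ne0$, apply Hyslop's theorem to the rationalization of $\CCC$. Otherwise $C\otimes_\ZZ\FF_p\ne0$ for some prime $p$.

The pointwise $t$-structure on $\Ind\KKK(\AAA)$ is compatible with the tensor product. The commutative algebra $\one\otimes_\ZZ\FF_p$ has homotopy objects only in degrees $0$ and $1$. They are a commutative algebra $Q$ and a $Q$-module $Q'$. We use the same letters for their images in $\Ind\CCC$. Since $Q'$ is a retract of $Q\otimes Q'$, the vanishing of $C\otimes Q$ would imply that of $C\otimes_\ZZ\FF_p$. Therefore $C\otimes Q\ne0$.

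For $X,Y\in\AAA$, the complex $\RHom(X,Y\otimes Q)$ in $\Ind\KKK(\AAA)$ is $\Hom_\AAA(X,Y)/p$ placed in degree zero. So the free $Q$-modules on objects of $\AAA$ form the ordinary category $\AAA\otimes\FF_p$. Their images generate the category $\CCC'$ of compact $Q$-modules in $\Ind\CCC$. Thus $\CCC'$ is moderate over $\FF_p$. By Theorem~\ref{main} it has a derived fiber functor which does not annihilate $C\otimes Q$.
\end{proof}

\begin{Remark}
The fiber functors constructed here are exact in the stable sense, and do not take values in an abelian category. Theorem~\ref{deligne} therefore does not settle the conjecture of \cite{BEO}, and its proof uses no case of that conjecture. Also, Theorem~\ref{main} requires an ordinary category which maps to $\CCC$ itself, because Lemma~\ref{universal} is a statement about ordinary categories. We make no claim when only the homotopy category $\mathrm{h}\CCC$ is assumed to be Schur-finite.
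\end{Remark}

\begin{thebibliography}{99}

\bibitem{Bal}
P. Balmer, The spectrum of prime ideals in tensor triangulated categories, J. Reine Angew. Math. 588 (2005), 149--168.

\bibitem{BEO}
D. Benson, P. Etingof and V. Ostrik, New incompressible symmetric tensor categories in positive characteristic, Duke Math. J. 172 (2023), 105--200.

\bibitem{Bh}
B. Bhatt, Algebraization and Tannaka duality, Camb. J. Math. 4 (2016), 403--461.

\bibitem{BHL}
B. Bhatt and D. Halpern-Leistner, Tannaka duality revisited, Adv. Math. 316 (2017), 576--612.

\bibitem{Cou}
K. Coulembier, Monoidal abelian envelopes, Compositio Math. 157 (2021), 1584--1609.

\bibitem{CEO}
K. Coulembier, P. Etingof and V. Ostrik, On Frobenius exact symmetric tensor categories, with an appendix by A. Kleshchev, Ann. of Math. 197 (2023), 1235--1279.

\bibitem{CF}
K. Coulembier and J. Flake, The Benson--Etingof--Ostrik conjecture for finite tensor categories, preprint (2026), arXiv:2610.04096.

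\bibitem{DP}
C. De Concini and C. Procesi, A characteristic free approach to invariant theory, Adv. Math. 21 (1976), 330--354.

\bibitem{Del}
P. Deligne, Cat\'egories tensorielles, Mosc. Math. J. 2 (2002), 227--248.

\bibitem{Del2}
P. Deligne, La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel, Algebraic Groups and Homogeneous Spaces, Tata Inst. Fund. Res. (2007), 209--273.

\bibitem{DM}
P. Deligne and J. Milne, Tannakian categories, Lecture Notes in Math. 900, Springer (1982), 101--228.

\bibitem{FI}
H. Fukuyama and I. Iwanari, Monoidal infinity category of complexes from Tannakian viewpoint, Math. Ann. 356 (2013), 519--553.

\bibitem{Hys}
L. Hyslop, A nilpotence theorem for rational rigid 2-rings of moderate growth, preprint (2026), arXiv:2605.24637.

\bibitem{Iw}
I. Iwanari, Tannaka duality and stable infinity-categories, J. Topol. 11 (2018), 469--526.

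\bibitem{Jam}
G. D. James, The Representation Theory of the Symmetric Groups, Lecture Notes in Math. 682, Springer (1978).

\bibitem{Jan}
J. C. Jantzen, Representations of Algebraic Groups, second edition, Amer. Math. Soc. (2003).

\bibitem{Kem}
A. R. Kemer, The standard identity in characteristic $p$: a conjecture of I. B. Volichenko, Israel J. Math. 81 (1993), 343--355.

\bibitem{Kem2}
A. R. Kemer, Multilinear identities of the algebras over a field of characteristic $p$, Internat. J. Algebra Comput. 5 (1995), 189--197.

\bibitem{HA}
J. Lurie, Higher Algebra, version of September 2017.

\bibitem{SAG}
J. Lurie, Spectral Algebraic Geometry, version of February 2018.

\bibitem{Mat}
A. Mathew, The Galois group of a stable homotopy theory, Adv. Math. 291 (2016), 403--541.

\bibitem{MNN}
A. Mathew, N. Naumann and J. Noel, Nilpotence and descent in equivariant stable homotopy theory, Adv. Math. 305 (2017), 994--1084.

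\bibitem{Maz}
C. Mazza, Schur functors and motives, K-Theory 33 (2004), 89--106.

\bibitem{Mur}
G. E. Murphy, The representations of Hecke algebras of type $A_n$, J. Algebra 173 (1995), 97--121.

\bibitem{NTV}
J. Nuiten, B. To\"en and G. Vezzosi, Algebraic $\infty$-categories, $\Theta$-categories and Tannakian duality, preprint (2026), arXiv:2612.24919.

\bibitem{OAI}
OpenAI, Fiber functors for finite symmetric tensor categories in positive characteristic, preprint (2026), github.com/openai/math.

\bibitem{Os}
V. Ostrik, On symmetric fusion categories in positive characteristic, Selecta Math. 26 (2020), Paper No. 36.

\bibitem{Pro}
C. Procesi, A formal inverse to the Cayley--Hamilton theorem, J. Algebra 107 (1987), 63--74.

\bibitem{Reg}
A. Regev, Existence of identities in $A\otimes B$, Israel J. Math. 11 (1972), 131--152.

\bibitem{Sm}
L. W. Small, An example in P.I. rings, J. Algebra 17 (1971), 434--436.

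\end{thebibliography}
\end{document}
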